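# The Hilbert series of the Nichols algebra associated to the symmetric group on six letters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathscr B_6$ be the Nichols–Woronowicz algebra model for Schubert calculus on $\mathbb S_6$, the first infinite dimensional algebra in its series. We determine its Hilbert series as an explicit infinite product. It follows that $\mathscr B_6$ has intermediate growth. We also show that it is not finitely presented. The proof realizes $\mathbb S_6$-covers of the line as families of $\mathsf E_8$-bundles on the icosahedral orbifold. An appendix contains the required computations with roots.

## 1. Introduction

Bazlov [3] attached to each finite Coxeter group a Nichols algebra which contains the coinvariant algebra and the nilCoxeter algebra. Bärligea [2] proved the positivity of skew divided difference operators in this algebra. For $\mathbb S_m$, it is a quotient $\mathscr B_m$ of the Fomin–Kirillov algebra $\mathscr E_m$ [12, 16].

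The question of the size of these algebras goes back to [12]. For $m=3,4,5$, the two algebras coincide and have Hilbert series $[2]^2[3]$, $[2]^2[3]^2[4]^2$ and $[4]^4[5]^2[6]^4$, where $[n]=1+\dots+t^{n-1}$. Recently, Andruskiewitsch, Angiono, Heckenberger, Lentner, Reiher and Vendramin [1] proved that $\mathscr B_m$ is infinite dimensional for $m\ge6$. Zhang [19] found an element of degree 14 in the kernel of $\mathscr E_6\to\mathscr B_6$. In the present work, we compute the dimension of $\mathscr B_6$ in every degree.

### 1.1. The algebra

Let $V$ be spanned by symbols $x_{ij}=-x_{ji}$, where $1\le i\ne j\le 6$, with braiding $x_{ij}\otimes v\mapsto (ij)v\otimes x_{ij}$. The algebra $\mathscr B_6=\bigoplus_b\mathscr B_6^b$ is the quotient of the complex tensor algebra of $V$ by the kernels of the braided symmetrizers. We put $H(t)=\sum_b\dim\mathscr B_6^b\,t^b$.

### 1.2. Summary of results

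**Theorem 1.1.** *We have*
$$
H(t)=\prod_{j\ge1}\frac{(1-t^{2j})^8(1-t^{3j})^4(1-t^{5j})^2}{(1-t^j)^{14}}\prod_{\substack{j\ge1\\ \gcd(j,30)=1}}(1+t^j).
$$

**Theorem 1.2.** *We have $\log\dim\mathscr B_6^b\sim2\pi\sqrt{7b/5}$. Moreover, $\mathscr B_6$ has a minimal relation in every positive degree divisible by $60$. Thus it has intermediate growth and is not finitely presented.*

*Remark 1.3.* The product begins with
$$1+15t+125t^2+765t^3+3831t^4+16605t^5+64432t^6+228855t^7+755777t^8+\cdots.$$
This agrees with the low degree computer calculations for $\mathscr E_6$, which we do not use. We do not determine the Hilbert series of $\mathscr E_6$ itself.

Kapranov and Schechtman [14] identified the homology of a Nichols algebra with the stalks of an intersection complex. For $m\le5$, Chang [9] studied these stalks by compactifying Hurwitz spaces with the help of the prehomogeneous vector spaces which parametrize algebras of rank $m$. We follow this strategy. For $m=6$, we replace the prehomogeneous space by a smooth stack of infinite type, built from Borovik's subgroup of $\mathsf E_8$ [5]. The resulting spaces are not proper. We compute the defect by an argument modeled on [6, 7].

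### Organization

Section 2 studies the stack, and Section 3 the spaces of maps into it. Section 4 relates these spaces to the intersection complex. Section 5 computes their Euler characteristics, and Section 6 concludes. Appendix A is independent of the rest of the text.

## 2. Bundles on the icosahedral orbifold

In this section, we construct a smooth stack of dimension zero which contains $B\mathbb S_6$ as a dense open substack.

*Convention 2.1.* Except in Section 4, we work over $\mathbb C$. The symbol $\chi$ denotes the orbifold Euler characteristic, and $\chi_{\rm coh}$ the Euler characteristic of coherent cohomology. We write $[\mathsf P]=1$ if the statement $\mathsf P$ holds, and $[\mathsf P]=0$ otherwise.

Let $G$ be the group of type $\mathsf E_8$, with Lie algebra $\mathfrak g$, Weyl group $W$, and fundamental weights $\omega_i$ in Bourbaki's labeling. We identify characters and cocharacters with the root lattice $Q$, in which roots have norm $(\alpha,\alpha)=2$.

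Let $\Gamma\subset PGL_2$ be the icosahedral group and $\tilde\Gamma\subset SL_2$ its preimage. The orbifold $Y=[\mathbb P^1/\Gamma]$ has three stacky points, of orders $p=2,3,5$. We denote the local monodromies of a bundle at these points by $g_p$.

**Fact 2.2** ([5], [10], [15, 1.10]). *There is a homomorphism $\Gamma\to G$ with centralizer $\mathbb S_6$. The centralizers $M_2,M_3,M_5$ of the images of elements of orders $2,3,5$ have types $\mathsf D_8,\mathsf A_8,\mathsf A_4\mathsf A_4$.*

We put $M_1=G$. Let $\mathcal E_\circ$ be the flat bundle on $Y$ given by Fact 2.2. Let $\mathcal X$ be its connected component in $\operatorname{Bun}_G(Y)$.

### 2.1. Points and slices

Let $G'$ be connected and reductive. The stack $\operatorname{Bun}_{G'}(Y)$ is smooth with tangent complex $R\Gamma(Y,\operatorname{ad})[1]$, and its components are the topological types. If the derived group is simply connected, a type consists of the conjugacy classes of the $g_p$ and a compatible bundle for the abelianization.

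Commuting homomorphisms $\sigma\colon\tilde\Gamma\to G'$ and $\nu\colon\mathbb G_m\to G'$ with $\sigma(-1)=\nu(-1)$ define a bundle $\mathcal E(\sigma,\nu)$ on $Y$. We normalize it so that $\nu$-weight $j$ corresponds to $\mathcal O(-j)$ on $\mathbb P^1$.

Every bundle has this form. Indeed, its pullback to $\mathbb P^1$ is split, hence $SL_2$-equivariant. The lift of $\tilde\Gamma$ to $\operatorname{Aut}\rtimes SL_2$ can then be conjugated into the Levi factor $Z_{G'}(\nu)\times SL_2$. In particular, there are countably many bundles, and each component has a unique open point. Points with $\nu=0$ are open.

The stack $\mathcal X$ has dimension zero. Hence $\mathcal L=\det R\Gamma(Y,\operatorname{ad})^{-1}$ has a canonical section $\theta$. Its divisor $D$ has complement $\{\mathcal E_\circ\}=B\mathbb S_6$.

*Notation 2.3.* Write a point of $D$ as $x=\mathcal E(\sigma,s\omega)$, with $s\ge1$ and $\omega$ dominant and primitive. Let $\mathfrak g_j$ denote the $\omega$-weight spaces and also the associated bundles on $Y$. Let $L\subset P$ have Lie algebras $\mathfrak g_0\subset\mathfrak g_{\ge0}$. For $j>0$, put
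$$n_j=h^1(Y,\mathfrak g_j),\qquad u_j=h^0(Y,\mathfrak g_{-j}),\qquad\delta_j=n_j-u_j.$$

The only other cohomology of $\operatorname{ad}x$ is $H^0(\mathfrak g_0)$. The orbifold Riemann–Roch theorem gives
$$
\delta_j=\dim\mathfrak g_j-\sum_p\dim\mathfrak g_j^{g_p},\qquad\sum_j\delta_j=\dim Z_L(\sigma),\qquad\sum_jj(n_j+u_j)=s(\omega,\omega).\tag{2.1}
$$
For the last equation, we use $\sum_\alpha(\alpha,\omega)^2=60(\omega,\omega)$. The age terms cancel because $M_p$ is semisimple, so that the roots in each eigenspace of $g_p$ add up to zero.

Consider the $P$-bundles whose Levi quotient is identified with $x$. Since $H^0(\mathfrak g_j)=0$ for $j>0$, they form an affine space $N$. The group $\omega(\mathbb G_m)$ acts on $N$ with $n_j$ coordinates of weight $j$. The map $N\to\mathcal X$ is smooth at the origin, hence everywhere. On $N$, the section $\theta$ is homogeneous of degree $s(\omega,\omega)$. The points of $N\setminus0$ have automorphism groups of smaller dimension than $x$.

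### 2.2. Rays

**Definition 2.4.** We call $x\in D$ a *ray* if $\dim Z_L(\sigma)=1$. In this case, we put $A_x=Z_L(\sigma)/\omega(\mathbb G_m)$.

**Proposition 2.5.** *For a ray, we have $\omega=\omega_{10-k}$ with $2\le k\le6$. Moreover, $(\omega,\omega)=k(k-1)$ and*
$$\sum_j\delta_jX^j=X^k+X^{k-1}-X.\tag{2.2}$$
*For $k=2,\dots,6$, the number $r_k(s)$ of rays with invariants $(k,s)$ is respectively*
$$[\gcd(s,30)=1],\qquad[2\nmid s]\,(1+[5\mid s]),\qquad[5\nmid s],\qquad[3\nmid s],\qquad2\,[2\nmid s].$$

*Proof.* The Levi subgroup $L$ is maximal, and $\sigma$ has finite centralizer in $L_{\rm ad}$. By [15, 1.8, 1.9], this excludes the types $\mathsf D_7$, $\mathsf A_7$ and $\mathsf A_6\mathsf A_1$. The five stated weights remain.

The rays are the open points of those components of $\operatorname{Bun}_L(Y)$ which map to $\mathcal X$, have dimension $-1$, and have $s>0$. The class of $g_p$ in $L$ amounts to an orbit of the Weyl group of $M_p$ on $W\omega$. By (2.1) and Lemma A.1, the dimension is $-1$ precisely when all three orbits occur in the table of that lemma. The table also gives (2.2).

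The line bundle attached to the character $\omega$ has degree $-s\binom k2/30$. Compatibility with the local monodromy means that the class of the $p$-th orbit in $Q/Q_p\cong\mathbb Z/p$ is a fixed nonzero multiple of $s\binom k2$. Here $Q_p$ is the root lattice of $M_p$. Counting the entries of the table with these classes gives $r_k(s)$. ∎

Let $x_1$ be the ray with $(k,s)=(2,1)$.

**Proposition 2.6.** *Let $X\to\mathcal X$ be a smooth map from a variety. Let $E$ be a prime divisor over $X$, and let $\operatorname{ld}(E)\in\frac12\mathbb Z$ be its log discrepancy for the pair $(X,\frac12D)$. Then $\operatorname{ld}(E)\ge1$, unless $E$ is a component of the preimage of $x_1$. In that case, $\operatorname{ord}_E\theta=1$ and $\operatorname{ld}(E)=\frac12$.*

*Proof.* Let $x$ be the image of the generic point of $E$. We use induction on $\dim\operatorname{Aut}x$, the case $x=\mathcal E_\circ$ being clear. After passing to a smooth cover, we may assume that $X$ is smooth over $N$.

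Take the stacky weighted blow-up of the preimage of the origin, with exceptional divisor $E_0$ and strict transform $\tilde D$. The log discrepancy of $E_0$ is
$$\sum_jjn_j-\tfrac12\sum_jj(n_j+u_j)=\tfrac12\sum_jj\delta_j.$$
The pair formed by the blow-up and $E_0+\frac12\tilde D$ is smooth locally the product of $(N\setminus0,\frac12D)$ and $(\mathbb A^1,0)$. By induction, it is purely log terminal. Consequently,
$$\operatorname{ld}(E)\ge\operatorname{ord}_E(E_0)\cdot\tfrac12\sum_jj\delta_j,$$
with equality only if $\operatorname{ord}_E$ is proportional to $\operatorname{ord}_{E_0}$.

The weights of $N$ are at most $(\tilde\alpha,\omega)$, where $\tilde\alpha$ is the highest root. Thus $\operatorname{ord}_E(E_0)\ge1/(\tilde\alpha,\omega)$. By Lemma A.2, we get $\operatorname{ld}(E)>\frac12$, unless $\omega=\omega_8$ and $\operatorname{ord}_E=\frac12\operatorname{ord}_{E_0}$.

In the remaining case, $\operatorname{ld}(E)\ge\frac12$, all weights of $N$ equal $2$, and $\operatorname{ld}(E)=n_2-s/2$. The bundle $\mathfrak g_2$ has rank one, so Serre duality gives $n_2\le1+(s-1)/30$. Hence $s=n_2=1$. This means that $x=x_1$, that $N$ is a line of weight $2$, and that $\theta$ is a coordinate on it. ∎

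In particular, $D$ is reduced and irreducible, with generic point $x_1$.

**Proposition 2.7.** *Up to an automorphism of $\mathbb S_6$, the monodromy around $D$ is a transposition. For a ray, the number $w_k=720/(k(k-1)|A_x|)$ equals $15,20,30,36,24$ for $k=2,\dots,6$.*

*Proof.* The slice at $x_1$ shows that the monodromy is the involution $\omega_8(-1)$. The gauge group of $\mathcal E_\circ$ is connected, because $\pi_1G=\pi_2G=0$ and the $M_p$ are connected. Hence $\mathcal X$ is simply connected, and the conjugates of this involution generate $\mathbb S_6$. It is therefore odd, which proves the first claim.

Let $x$ be a ray and let $G'=Z_G(\omega(\mu_k))$. This group is semisimple with center $\mu_k$. The groups $L_{\rm ad}$ and $G'_{\rm ad}$ are the products of a common factor with $PGL_{k-1}$ and $PGL_k$ respectively.

By (2.2), the component of $x$ in $\operatorname{Bun}_{G'}(Y)$ has dimension zero. Its open point has $\nu=0$, so it is a reduction of $\mathcal E_\circ$. The automorphism group of this point is the centralizer in $\mathbb S_6$ of an element of order $k$.

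The open point and $x$ induce the same bundle for the common factor, since both induced bundles are rigid. The factors of type $\mathsf A$ contribute no automorphisms, by Schur's lemma. As $\tilde\Gamma$ is perfect, it follows that $k|A_x|$ is the order of that centralizer. For $k=3,4,5,6$, this order is $18,8,5,6$. For $x_1$, it is $48$.

Finally, by [15, 1.10], there are two classes of homomorphisms $\Gamma\to(\mathsf E_7)_{\rm ad}$ with finite centralizer, and they differ by an automorphism of $\Gamma$. So $|A_x|=24$ for all rays with $k=2$. ∎

The next lemma is a form of the logarithmic Gauss–Bonnet theorem.

**Lemma 2.8.** *Let $G'\subseteq G$ be connected and reductive. Let $\mathcal X'$ be a zero-dimensional component of $\operatorname{Bun}_{G'}(Y)$ which maps to $\mathcal X$. Let $\psi\colon X\to\mathcal X'$ be a smooth map from a compact complex orbifold, with relative tangent bundle $T_\psi$. Then*
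$$\chi(X\setminus D)=\int_Xc_{\rm top}(T_\psi).$$

*Proof.* The pullback of $\mathcal L$ has a canonical connection along $T_\psi$, for which $\theta$ is flat. Subtract it from the Chern connection of a Hermitian metric. This gives a $C^\infty$ section of $T_\psi^*$, which equals $\partial\log\|\theta\|^2$ outside $D$.

At a point of $D$, the kernel of $T_\psi\to T_X$ is the Lie algebra of automorphisms. It contains $\nu\ne0$, which acts on $\mathcal L$ with weight $(\nu,\nu)$. Thus the section has no zero on $D$. Now apply the Poincaré–Hopf theorem to the exhaustion function $-\log\|\theta\|^2$ on $X\setminus D$. ∎

## 3. Hurwitz spaces

In this section, we enlarge the Hurwitz spaces of $\mathbb S_6$ and recall their relation to $\mathscr B_6$.

Let $C$ be the projective line with coordinate $z$ and a stacky point of order $60$ at infinity. Fix a point $\iota\colon\operatorname{Spec}\mathbb C\to C$ over infinity. Let $\mathbb A^{(b)}$ be the space of effective divisors of degree $b$ on $\mathbb A^1$.

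**Definition 3.1.** Let $\mathcal M_b$ classify maps $\phi\colon C\to\mathcal X$ with $\deg\phi^*\mathcal L=b$, together with a framing $\phi\circ\iota\cong\mathcal E_\circ$. Define $\pi\colon\mathcal M_b\to\mathbb A^{(b)}$ by $\pi(\phi)=\phi^*D$, and put $F_b=\pi^{-1}(b\cdot0)$.

We also regard $\phi$ as a $G$-bundle on $C\times Y$.

**Proposition 3.2.** *The stack $\mathcal M_b$ is a smooth algebraic space of finite type and dimension $b$. The fiber over $\sum b_iz_i$, with distinct $z_i$, is $\prod F_{b_i}$. Over the reduced divisors, $\pi$ is the covering given by the Hurwitz action on $b$-tuples of transpositions. For $b\ge2$, we have $\dim F_b\le b/2-1$.*

*Proof.* Outside $\pi(\phi)$, the map $\phi$ is a framed $\mathbb S_6$-torsor. This is an arbitrary tuple of local monodromies, since $\mathbb S_6$ has exponent $60$. Hence there are no automorphisms, and gluing formal discs gives the description of the fibers.

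The derived direct image of the adjoint bundle on $C$ is a torsion sheaf of length $b$, placed in degree one. Thus $h^1=b$, and $H^2$ vanishes after any twist by a line bundle from $C$. So $\mathcal M_b$ is smooth of dimension $b$, and it maps smoothly to each stack of jets of $\mathcal X$ at $z=0$.

An arc with contact order $b$ is centered at a point with $h^1\le b$. By (2.1), there are finitely many such points. The arc is determined by its jet of order $2b$ in the corresponding slice, by Hensel's lemma. This proves that $\mathcal M_b$ is of finite type.

An arc with contact order one is a coordinate on the slice at $x_1$. It is unique up to isomorphism, and all $48$ automorphisms of its generic fiber extend. Thus $F_1$ is the set of transpositions, and we obtain the Hurwitz covering.

Finally, $F_b$ is the preimage of the locus of jets with contact order $b$. By [11, Theorem A], the codimension of this locus is a minimum of numbers
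$$\frac b2+\sum_im_i\operatorname{ld}(E_i),\qquad\text{where } m_i\in\mathbb Z_{\ge0},\quad\sum_im_i\operatorname{ord}_{E_i}\theta=b,$$
and where the $E_i$ are the divisors of a log resolution. By Proposition 2.6, these numbers are at least $b/2+1$ if $b\ge2$. ∎

Let $I_b$ be the intersection complex on $\mathbb A^{(b)}$ of the permutation local system of the Hurwitz covering. We normalize all intersection complexes to lie generically in degree zero.

**Theorem 3.3** ([14, Section 3.3], [18]). *The degree $b$ part of $\operatorname{Tor}_i^{\mathscr B_6}(\mathbb C,\mathbb C)$ has the same dimension as the stalk $\mathcal H^{b-i}(I_b)_{b\cdot0}$.*

Here [14] is applied to the transpositions with constant cocycle $-1$. By [18], the corresponding Nichols algebra differs from $\mathscr B_6$ by a group cocycle twist, which preserves these dimensions. The bar complex now gives
$$\frac1{H(-t)}=\sum_b\chi\big((I_b)_{b\cdot0}\big)\,t^b.\tag{3.1}$$

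## 4. The intersection complex

In this section, we express $I_b$ in terms of the spaces $\mathcal M_{b'}$ with $b'\le b$.

We bound $b$ and reduce to a finite field $\mathbb F_q$ of large characteristic, over which all data are split. This does not change the dimensions and Euler characteristics of the fibers, or the dimensions of the stalks of $I_b$ [4, Section 6].

*Notation 4.1.* Let $K$ be the Grothendieck ring of mixed Frobenius modules, and let $\mathbf L=[\overline{\mathbb Q}_\ell(-1)]$. Let $\operatorname{Exp}$ denote the class of the symmetric algebra. For $f\in K[[t]]$, put $f^*(t)=f^\vee(\mathbf Lt)$.

Let $K_b$ be the Grothendieck group of mixed sheaves on $\mathbb A^{(b)}$. Its elements are determined by their trace functions over all finite extensions. Addition of divisors makes $\prod_bK_b$ a commutative ring. We denote by $*$ the ring involution which acts on $K_b$ as $\mathbf L^b$ times Verdier duality.

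For $f\in tK[[t]]$, regard the coefficient of $t^b$ as a constant class on the small diagonal $\mathbb A^1\subset\mathbb A^{(b)}$. Let $\mathcal S(f)\in\prod_bK_b$ be the symmetric algebra on these classes. Its trace function is the Euler product over $\mathbb A^1$ with local factor $\operatorname{Exp}f$, and
$$\mathcal S(f+f')=\mathcal S(f)\mathcal S(f'),\qquad\mathcal S(f)^*=\mathcal S(\mathbf L^{-1}f^*).$$

For $p\in\{1,2,3,5\}$, decompose the $m$-th eigenspace of $g_p$ in $\mathfrak g$ under the principal $SL_2$ of $M_p$, where $g_1=1$. By Lemma A.3, there are eight summands. Denote their dimensions by $2e_i(p,m)+1$. The numbers $d_i=e_i(1,m)$ are the exponents $1,7,\dots,29$. Put
$$f_p=\sum_{m\ge1}\sum_{i=1}^8\mathbf L^{30m/p-1-e_i(p,m)}\,t^{60m/p},\qquad f=f_2+f_3+f_5+(\mathbf L-2)f_1.$$

**Theorem 4.2.** *We have $\sum_b[I_b]=\mathcal S(f)\cdot\sum_b[\pi_!\overline{\mathbb Q}_{\ell,\mathcal M_b}]$.*

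### 4.1. Singular bundles

Besides $C\times Y$, we use the surfaces $[\mathbb P^2/\mu_p]$, where $\mu_p$ scales the affine coordinate $y$. On these, we frame bundles along the line at infinity $l_\infty$ by the trivial bundle with action $g_p$.

Such framed bundles are based maps from $\mathbb P^1$ to the Kashiwara flag scheme of affine $\mathsf E_8$, for the maximal parabolic with Levi factor $M_p$. For $p=1$, see [6]; the general case follows by taking $\mu_p$-fixed points. The space $\mathcal N_{p,m}$ of maps of degree $m$ is smooth of dimension
$$-\chi_{\rm coh}(\operatorname{ad}(-l_\infty))=60m/p.$$

As in [13], a *$G$-sheaf* is a torsion-free sheaf $\mathcal F$ with the structure of an adjoint $G$-bundle on its locally free locus. This structure is encoded by the Killing form and the Cartan $3$-form, which extend across codimension two. Framed $G$-sheaves therefore form an algebraic space locally of finite type. Since $GL_{248}/G$ is affine, $\mathcal F^{\vee\vee}$ is an adjoint $G$-bundle.

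The formal germ of $\mathcal F$ at a point with stabilizer $\mu_p$ is thus a $\mu_p$-stable submodule of finite colength in $\mathfrak g[[z,y]]$. This also holds over finite fields, by Lang's theorem for $M_p$. The *charge* of the germ is the dimension of the space of invariants in the quotient.

Let $\overline{\mathcal M}_b$ and $\overline{\mathcal N}_{p,m}$ be the closures of the spaces of bundles among framed $G$-sheaves.

**Lemma 4.3.** *A framed $G$-sheaf lies in one of these closures if and only if all its germs can be deformed to bundles. The Frobenius trace on the intersection complex at this sheaf is a product of local factors. Each factor depends only on the germ, and not on the surface.*

*Proof.* The obstruction to gluing deformations of the germs lies in $H^2$ of the sheaf of infinitesimal automorphisms preserving the framing. Outside finitely many points, this sheaf is $\mathcal F^{\vee\vee}$ twisted down at infinity. So the obstruction group vanishes, by the proof of Proposition 3.2 on $C\times Y$ and by Serre duality on $\mathbb P^2$.

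The deformation space of $\mathcal F$ is therefore formally smooth over the product of the versal spaces of its germs. The locus of bundles is the preimage of the product of the loci of bundles. Artin approximation, smooth pullback and the Künneth formula give the claim. ∎

A singular germ which deforms to a bundle has positive charge. Indeed, insert it into the trivial bundle on $[\mathbb P^2/\mu_p]$. The result lies in some $\overline{\mathcal N}_{p,m}$ with $m>0$, and the charge is $60m/p$.

**Lemma 4.4.** *There are series $\tilde f_p\in tK[[t]]$ such that the trace of $\operatorname{Exp}\tilde f_p$ is the sum, over all germs, of the local factor times $t^{\rm charge}$. Both $h_p=\tilde f_p$ and $h_p=f_p$ solve the equations*
$$\sum_m[R\Gamma_c(\mathcal N_{p,m})]\,t^{60m/p}=\operatorname{Exp}\big(h_p^*-\mathbf Lh_p-\mathbf L(\mathbf L-1)h_1\big),\qquad p=1,2,3,5.\tag{4.1}$$

*Proof.* The space $\overline{\mathcal N}_{p,m}$ is proper over the ADHM space of framed torsion-free sheaves. Indeed, suppose that one of the defining tensors acquires a pole in a one-parameter family. Its leading term is a nonzero section of a framed bundle which vanishes on $l_\infty$, and no such section exists.

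The ADHM space is projective over an affine cone, which the dilations of $\mathbb A^2$ contract to its vertex. The fiber of $\overline{\mathcal N}_{p,m}$ over the vertex consists of the germs of charge $60m/p$, inserted at the origin of the trivial bundle. By contraction, the intersection cohomology of $\overline{\mathcal N}_{p,m}$ is the cohomology of this fiber with coefficients in the intersection complex.

Define $\operatorname{Exp}\tilde f_p$ as the generating series of these groups. By duality, the series with compact supports is $\operatorname{Exp}\tilde f_p^*$. By Lemma 4.3, it is also the left side of (4.1) multiplied by $\operatorname{Exp}(\mathbf L\tilde f_p+\mathbf L(\mathbf L-1)\tilde f_1)$. This proves (4.1) for $\tilde f_p$.

For $f_p$, we use the affine Gindikin–Karpelevich formula of [7], proved unconditionally in [8]. On the affine Kac–Moody group over $\mathbb F_q((z))$, put $\varphi(u^-z^{-\gamma}g)=q^{-\operatorname{ht}\gamma}X^\gamma$ for $u^-$ lower unipotent and $g$ integral, and extend by zero. If $\beta_0$ is the minimal imaginary root, the formula reads
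$$\int_{\hat U}\varphi=\prod_{\beta>0}\Big(\frac{1-q^{-1}X^\beta}{1-X^\beta}\Big)^{\operatorname{mult}\beta}\ \prod_{i=1}^8\prod_{j\ge1}\frac{1-q^{-d_i}X^{j\beta_0}}{1-q^{-d_i-1}X^{j\beta_0}}.$$

Integrate first over $\hat U\cap M_p$. This splits off the factors belonging to the roots of $M_p$. What remains is a sum over the based maps which leave the big cell only at $z=0$. A map of degree $m$ contributes an average of monomials $q^{(2\rho_p,\gamma)-\operatorname{ht}\gamma}X^\gamma$, where $\gamma$ has coefficient $m$ at the node outside $M_p$. Here $\rho_p$ is the half sum of the positive roots of $M_p$.

Since $\operatorname{ht}\gamma=(\rho_p,\gamma)+30m/p$, we count these maps by substituting $X^\gamma=q^{30m/p-(\rho_p,\gamma)}t^{60m/p}$. By factorization [6], the count of all based maps is the Euler product over $\mathbb A^1$. It is $\operatorname{Exp}$ of
$$\sum_m\mathbf L^{30m/p}\,t^{60m/p}\sum_{i=1}^8\Big(\mathbf L^{e_i(p,m)+1}-\mathbf L^{-e_i(p,m)}-[p\mid m](\mathbf L-1)\mathbf L^{-d_i}\Big).$$
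This series equals $f_p^*-\mathbf Lf_p-\mathbf L(\mathbf L-1)f_1$. ∎

**Lemma 4.5.** *The map $\pi$ extends to a proper map $\overline{\mathcal M}_b\to\mathbb A^{(b)}$. The divisor $\pi(\mathcal F)-\pi(\mathcal F^{\vee\vee})$ is the projection of the singular points, weighted by their charges.*

*Proof.* The determinant of cohomology along $Y$ defines the extension and gives the formula. The space $\overline{\mathcal M}_b$ is of finite type, because the double duals and the colengths are bounded. It suffices to check the valuative criterion for a discrete valuation ring $R$ whose generic point maps to the dense open subspace $\mathcal M_b$.

Let $B\subset\mathbb A^1_R$ be the given divisor. After extending $R$, the $\mathbb S_6$-torsor extends uniquely to $C_R\setminus B$, by Abhyankar's lemma and purity. The bundle is now defined outside a subset of codimension two in $C_R\times Y$.

The reflexive extension of its adjoint bundle is flat over $R$ and has torsion-free special fiber. It is a family of $G$-sheaves, since $GL_{248}/G$ is affine. Conversely, any extension is reflexive. By the positivity of charges, it agrees with the torsor outside $B$. So the extension is unique. ∎

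### 4.2. Proof of Theorem 4.2

Let $\mathcal J=\sum\mathcal J_b$ be the right side of the asserted equation. Put $\tilde f=\tilde f_2+\tilde f_3+\tilde f_5+(\mathbf L-2)\tilde f_1$. By Lemmas 4.3–4.5, replacing $f$ by $\tilde f$ in $\mathcal J$ gives the proper direct images of the intersection complexes of the $\overline{\mathcal M}_b$. These are self-dual.

By (4.1), the differences $h_p=f_p-\tilde f_p$ satisfy $h_p^*=\mathbf Lh_p+\mathbf L(\mathbf L-1)h_1$. Consequently,
$$(f-\tilde f)^*=\mathbf L(h_2+h_3+h_5)+\big(3\mathbf L(\mathbf L-1)+(\mathbf L^{-1}-2)\mathbf L^2\big)h_1=\mathbf L(f-\tilde f).$$
So $\mathcal S(f-\tilde f)$ is self-dual, and hence $\mathcal J$ is self-dual.

The classes $\mathcal J_b$ and $[I_b]$ agree on reduced divisors. Consider a divisor with $r<b$ distinct geometric points. The coefficient of $t^n$ in $f$ has weights at most $n-2$. Together with Proposition 3.2, this shows that the stalk of $\mathcal J_b$ has weights less than $b-r$. The same holds for $I_b$, by purity and the support condition.

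Suppose that $\mathcal J_b-[I_b]\ne0$, and choose a component of its support of maximal dimension $d$. Generically on this component, we obtain a nonzero virtual local system with weights less than $b-d$. By self-duality, its weights are symmetric about $b-d$. This is a contradiction. ∎

## 5. Euler characteristics

In this section, we compute $Z(t)=\sum_b\chi(F_b)t^b$.

Let $\mathbb T$ be the $60$-fold cover of the group of dilations of $\mathbb A^1$. It acts on $(C,\iota)$, hence on $\mathcal M_b$. If $\mathbb T$ acts on $X$ with finite stabilizers, we put $\chi'(X)=60\,\chi([X/\mathbb T])$.

Let $\mathcal M_b^\times$ be the locus where $\phi(0)\notin D$. The space of $r$ distinct ordered points of $\mathbb C^\times$ modulo dilation has Euler characteristic $(-1)^{r-1}(r-1)!$. Proposition 3.2 therefore gives
$$\log Z(t)=\sum_{b\ge1}\chi'(\mathcal M_b^\times)\,t^b.\tag{5.1}$$

To $\phi$ we attach its dominant splitting type $\lambda\in\frac1{60}Q$ on a general line $C\times\{y\}$. We also attach the finite set $S\subset Y$ where the type jumps. We stratify (5.1) by $(\lambda,S)$.

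**Proposition 5.1.** *The strata with $\lambda\neq0$ contribute to $Z(-t)$ the factor*
$$\prod_{k=2}^6\prod_{s\ge1}\Big(\frac{1-t^{s(k-1)}}{1-t^{sk}}\Big)^{w_kr_k(s)}.$$

*Proof.* Let $P=LU$ be the parabolic subgroup of $\lambda$. Over $C\times(Y\setminus S)$, we have the Harder–Narasimhan reduction to $P$. Its restriction to $z=0$ extends to a $P$-bundle on $Y$.

For a $P$-bundle $\mathcal P$, let $\Phi(\mathcal P)$ classify the $\phi\in\mathcal M_b$ with invariants $(\lambda,S)$, together with an isomorphism of this restriction with $\mathcal P$. The action of $\mathbb T$ on $\Phi(\mathcal P)$ has finite stabilizers, since $\lambda\ne0$. We have to integrate $\chi'(\Phi(\mathcal P))$ over the stack of those $\mathcal P$ which induce $\mathcal E_\circ$.

*Step 1: reduction to split bundles.* Let $x$ be the Levi quotient of $\mathcal P$, regarded as a $P$-bundle. We claim that $\chi'(\Phi(\mathcal P))=\chi'(\Phi(x))$.

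Choose an ordinary point $y_0\notin S$. The bundle $\mathcal P$ is obtained from $x$ by regluing at $y_0$ with some $u\in U(\mathbb C((y)))$. Over the formal disc at $y_0$, the bundle $\phi$ is isomorphic to the split bundle $\mathcal O(\lambda\infty)$. The isomorphisms which extend the given one at $z=0$ form a torsor under a pro-unipotent group.

Regard $u$ as an automorphism of $\mathcal O(\lambda\infty)$ which is constant in $z$. It is $\mathbb T$-invariant and trivial at infinity. Regluing by $u$ preserves $b$, $\lambda$, $S$ and the framing, and it identifies the two torsors. Dividing by a sufficiently small subgroup, we obtain a $\mathbb T$-space which is fibered in affine spaces over both $\Phi(\mathcal P)$ and $\Phi(x)$. This proves the claim.

*Step 2: localization.* The center of $L$ acts on $[\Phi(x)/\mathbb T]$, and only its fixed points contribute to $\chi'$. At a fixed point, $\phi$ is equivariant for dilations, with trivial action at infinity. Its splitting type on every horizontal line is then the cocharacter acting at $z=0$. Hence $S=\emptyset$, the center of $L$ is one-dimensional, and $\lambda=a\omega$ for a fundamental weight $\omega$.

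Let $d$ be the denominator of $a$. By the Rees construction, the fixed points are the $P$-bundles with Levi quotient identified with $x$, invariant under $\omega(\mu_d)$, and equipped with an isomorphism of the induced $G$-bundle with $\mathcal E_\circ$. The group $\operatorname{Aut}_L(x)$ acts freely on them, and $\mathbb T$ acts through $60a\omega$.

Thus $\chi'$ vanishes unless $\operatorname{Aut}_L(x)$ has rank one. In that case, $x=\mathcal E(\sigma,s\omega)$, and $s>0$ because a nonsplit $P$-bundle exists. The group $Z_L(\sigma)$ is reductive of rank one with a central torus, so $x$ is a ray.

Put $\epsilon_d=\chi([(N^{\mu_d}\setminus D)/\mathbb G_m])$. Then $\chi'(\Phi(x))=720\,\epsilon_d/a$. The stack of the $\mathcal P$ over $x$ has Euler characteristic $\epsilon_1/|A_x|$. So $x$ contributes to (5.1) the series
$$\sum_{a>0}\frac{720\,\epsilon_1\epsilon_d}{|A_x|\,a}\,t^{b},\qquad b=ask(k-1).\tag{5.2}$$

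*Step 3: evaluation.* The weighted projective stack $\mathbb P(N^{\mu_d})$ maps smoothly to a component of the stack of $Z_G(\omega(\mu_d))$-bundles. This component has dimension $\sum_{d\mid j}\delta_j-1$. If the dimension is not zero, then $N^{\mu_d}\subseteq D$ and $\epsilon_d=0$.

By (2.2), the dimension is zero exactly when $d\mid k$ or $d\mid k-1$. The relative tangent bundle then has class $\sum_{d\mid j}u_j\mathcal O(-j)$. Lemma 2.8 gives
$$\epsilon_d=\prod_{d\mid j}(-1)^{u_j}j^{-\delta_j}.$$
Hence $|\epsilon_1|=1/(k(k-1))$. For $d>1$, we have $|\epsilon_d|=1/k$ if $d\mid k$, and $|\epsilon_d|=1/(k-1)$ if $d\mid k-1$.

To find the signs, pull back the tangent complex of $\mathcal X$ along a fixed $\phi$. The result has class $\sum n_j\mathcal O(aj)-\sum u_j\mathcal O(-aj)-\mathcal O$ on $C$, and $\chi_{\rm coh}=b$. Thus
$$b=\sum_j\big(n_j\lfloor aj\rfloor+u_j\lceil aj\rceil\big)\equiv\lfloor ak\rfloor+\lfloor a(k-1)\rfloor-\lfloor a\rfloor+\sum_{d\nmid j}u_j\pmod2.$$
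So $(-1)^b\epsilon_1\epsilon_d$ is positive if $d\mid k-1$, and negative if $1<d\mid k$.

We now replace $t$ by $-t$ in (5.2). Since $\frac1{k(k-1)}=\frac1{k-1}-\frac1k$, we obtain
$$w_k\sum_{n\ge1}\frac{t^{nsk}-t^{ns(k-1)}}n.$$
Exponentiating gives the claim. ∎

Let $\kappa_{p,m}$ be the constants of Lemma A.3.

**Proposition 5.2.** *The strata with $\lambda=0$ contribute to $Z(\pm t)$ the factor*
$$\prod_{m\ge1}(1-t^{60m})^{240}\prod_{p=2,3,5}\ \prod_{m\ge1}(1-t^{60m/p})^{\kappa_{p,m}}.$$

*Proof.* For a point $y\in Y$ of order $p$, let $\operatorname{Gr}_y$ be the space of modifications of $\mathcal E_\circ$ at $y$ within $\mathcal X$. It is the affine partial flag variety with Levi factor $M_p$.

The framing identifies $\phi$ with $\mathcal E_\circ$ over $C\times(Y\setminus S)$. So $\phi$ is a collection of nonconstant based maps $\mathbb P^1\to\operatorname{Gr}_y$ for $y\in S$. A map of degree $m$ adds $60m/p$ to $b=-\chi_{\rm coh}(\operatorname{ad})$, as it does on $[\mathbb P^2/\mu_p]$. The condition $\phi(0)\notin D$ involves only the values at $0$. If $|S|\ge2$, we can dilate the maps independently, and the contribution vanishes.

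Let $S=\{y\}$. Consider $\chi'$ of the space of based maps with a given value at $0$. This function on $\operatorname{Gr}_y$ is constant on parahoric orbits. We evaluate it at a torus fixed point by localization, including loop rotation.

The fixed maps are the $n$-fold covers of the invariant curves joining the base point to the points $s_\beta$, where $\beta$ is a positive real affine root outside $M_p$. Each has weight $1/n$. The degree of the curve is the coefficient $m$ of $\beta$ at the node outside $M_p$, and distinct roots give distinct points.

Let $O_m$ be the union of the parahoric orbits of the $s_\beta$ with coefficient $m$. Then $y$ contributes
$$-\sum_m\chi(O_m\setminus D)\log(1-t^{60m/p}).$$
The ordinary points of $Y$ have Euler characteristic $-1$, and $\kappa_{1,m}=-240$. It remains to show that $\chi(O_m\setminus D)=-\kappa_{p,m}$.

Let $\hat{\mathcal X}\to\mathcal X$ be the bundle of Iwahori structures at $y$. Its fiber is the flag variety $\mathcal B$ of $M_p$. Let $W_p$ be the Weyl group of $M_p$, and let $\Delta$ be the product of its positive roots.

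Let $X$ be the variety of galleries of type $(i_1,\dots,i_l)$ in the affine flag variety which start in $\mathcal B$. The endpoint map $X\to\hat{\mathcal X}$ is smooth. Indeed, $\mathcal B\to\hat{\mathcal X}$ is étale, and each step comes from a $\mathbb P^1$-fibration of $\hat{\mathcal X}$.

The relative tangent bundle of $X\to\mathcal X$ has Chern roots $\alpha_{i_1},\dots,\alpha_{i_l}$ at the successive chambers, and the positive roots of $M_p$ at the last one. Integration over a step is the divided difference operator $\partial_i=(1-s_i)/\alpha_i$. Lemma 2.8 gives
$$\chi(X\setminus D)=\int_{\mathcal B}(1-s_{i_1})\cdots(1-s_{i_l})\Delta.$$

Identify Iwahori-invariant constructible functions with the group ring of the affine Weyl group. The direct image of the constant function on $X$ is then $\sum_{w\in W_p}w(1+s_{i_1})\cdots(1+s_{i_l})$. By linearity, the union of the cells in a coset $W_pv$, with $D$ removed, has Euler characteristic $\operatorname{sgn}(v)\int_{\mathcal B}v\Delta$.

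The preimage of $O_m$ is the disjoint union of these sets for $v=s_\beta$. Dividing by $\chi(\mathcal B)=\int_{\mathcal B}\Delta$, we get $-\kappa_{p,m}$. ∎

## 6. Proofs of the main theorems

*Proof of Theorem 1.1.* By (3.1) and Theorem 4.2, we have
$$\frac1{H(t)}=Z(-t)\prod_{m\ge1}\Big(\frac{1-t^{60m}}{(1-t^{30m})(1-t^{20m})(1-t^{12m})}\Big)^8.\tag{6.1}$$
Write $H(t)=\prod_j(1-t^j)^{-c_j}$. Proposition 5.1 contributes to $c_j$ the number
$$c_j'=\sum_{k=2}^6w_k\Big(r_k\big(\tfrac j{k-1}\big)-r_k\big(\tfrac jk\big)\Big),$$
where $r_k$ vanishes at nonintegers.

Let $c''_j$ be the contribution of Proposition 5.2 and of the product in (6.1). If $j=60m/p$ with $p\nmid m$, then $c''_j=\kappa_{p,m}-8$. If $60\mid j$, then $c''_j=240-112-72-40-16=0$. Both contributions depend only on $\gcd(j,60)$:

| $\gcd(j,60)$ | 1 | 3 | 5 | 15 | 2 | 6 | 10 | 30 | 4 | 12 | 20 | 60 |
|---|---|---|---|---|---|---|---|---|---|---|---|---|
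| $c'_j$ | 15 | 10 | 12 | 8 | 5 | 2 | 4 | −8 | 6 | 0 | 0 | 0 |
| $c''_j$ | 0 | 0 | 0 | 0 | 0 | 0 | 0 | 8 | 0 | 2 | 4 | 0 |

Adding the rows, we find
$$c_j=14-8[2\mid j]-4[3\mid j]-2[5\mid j]+[\gcd(j,60)=1]-[\gcd(j,60)=2].$$
This is the asserted formula. ∎

*Proof of Theorem 1.2.* The $c_j$ are nonnegative and periodic with mean $42/5$. So $\log H(e^{-\varepsilon})\sim7\pi^2/(5\varepsilon)$, and the coefficients of $H$ are nondecreasing. The Hardy–Ramanujan Tauberian theorem gives the growth.

Let $60\mid b$, and take the part of weight $b-2$ of the stalk at $b\cdot0$ in Theorem 4.2. Products of two or more factors have smaller weight. The only contributions are $H_c^{b-2}(F_b)$ and the coefficient of $\mathbf L^{b/2-1}t^b$ in $f$. The latter is positive because $d_1=1$.

Now $\mathcal H^i(I_b)_{b\cdot0}$ has weights at most $i$, and it vanishes for $i>b-2$. Hence it is nonzero for $i=b-2$. By Theorem 3.3, $\operatorname{Tor}_2$ is nonzero in degree $b$. ∎

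## Appendix A. Computations in the root system of type $\mathsf E_8$

Let $Q_p\subset Q$, $W_p$ and $\rho_p$ be the root lattice, the Weyl group and the half sum of the positive roots of the subsystem of type $\mathsf D_8$, $\mathsf A_8$ or $\mathsf A_4\mathsf A_4$, for $p=2,3,5$. The index $p=1$ refers to $\mathsf E_8$ itself. We have $Q/Q_p\cong\mathbb Z/p$.

For $p=2$, we record the absolute values of the eight standard coordinates of a vector, with exponents for repetitions. For a factor of type $\mathsf A$, we record the multiplicities of the consecutive values of the coordinates. For example, $221$ stands for the projection of $(0,0,1,1,2)$.

A starred entry below represents one $W_p$-orbit in each nonzero class of $Q/Q_p$. These orbits arise from each other by reversing and interchanging the words. All other entries lie in $Q_p$. A dagger indicates two orbits, obtained by interchanging the two words.

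**Lemma A.1.** *The table lists the $W_p$-orbits of vectors $\eta\in W\omega_{10-k}$ which are orthogonal to the fewest roots of the subsystem. After each colon, it gives the numbers of roots $\alpha$ of the subsystem with $(\alpha,\eta)=1,\dots,k$. The second column gives these numbers for $\mathsf E_8$.*

| $k$ | $\mathsf E_8$ | $\mathsf D_8$ | $\mathsf A_8$ | $\mathsf A_4\mathsf A_4$ |
|---|---|---|---|---|
| 2 | 56, 1 | $\frac12(1^8)^*$: 28, 0 | $63^*$: 18, 0 | $(41,32)^*$: 10, 0 |
| 3 | 54, 27, 2 | $\frac12(3^2,1^6)^*$: 27, 12, 1 | $333$: 18, 9, 0 | $(221,311)^*$, $(131,212)^\dagger$: 10, 5, 0 |
| 4 | 48, 30, 16, 3 | $(2^2,1^4,0^2)$: 24, 14, 8, 1 | $12321$: 16, 10, 4, 1 | $(1211,2111)^*$: 9, 6, 3, 0 |
| 5 | 40, 30, 20, 10, 4 | $(3,2^2,1^3,0^2)$: 20, 14, 10, 4, 2 | $122211^*$: 13, 10, 6, 3, 1 | $(11111,11111)$: 8, 6, 4, 2, 0 |
| 6 | 30, 30, 20, 15, 6, 5 | $\frac12(7,5^2,3^2,1^3)^*$: 15, 14, 10, 7, 3, 2 | $1121211$: 10, 10, 6, 5, 2, 1 | $(11111,1011101)^\dagger$: 6, 6, 4, 3, 0, 1 |

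*Proof.* We enumerate the vectors of norm $k(k-1)$ modulo $W_p$. The number of orthogonal positive roots is the number of pairs of equal coordinates. For $p=2$, one takes absolute values and counts pairs of zeros twice.

For $p=2$, we write $k(k-1)$ as a sum of eight squares, and $4k(k-1)$ as a sum of eight odd squares. The longest case, $k=6$, has sixteen candidates. The minima for $k=2,\dots,6$ are $28,16,9,6,5$.

In type $\mathsf A_{n-1}$, a word $m_0m_1\cdots$ has norm $\sum i^2m_i-(\sum im_i)^2/n$ and class $\sum im_i$ modulo $n$. For $p=3$, the class must be divisible by $3$. The minima are $18,9,5,3,2$. For $p=5$, the second class must be twice the first. The minima are $10,5,2,0,0$.

The vectors attaining the minima are those displayed. For $k\le4$, there is only one $W$-orbit of the given norm. For $k=5,6$, the displayed vectors are orthogonal to $16$ and $14$ positive roots of $\mathsf E_8$ respectively, which identifies their orbits. ∎

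**Lemma A.2.** *Let $\omega\neq0$ be dominant, and place the three subsystems $R_p$ in arbitrary positions. Then*
$$\sum_{\alpha>0}(\alpha,\omega)-\sum_{p=2,3,5}\ \sum_{\alpha\in R_p^+}|(\alpha,\omega)|\ge(\tilde\alpha,\omega).$$
*Equality is possible only if $\omega$ is a multiple of $\omega_8$.*

*Proof.* The dominant conjugates of $\rho_2,\rho_3,\rho_5$ are $\omega_1+\omega_4+\omega_6+\omega_8$, $\omega_4+\omega_7$ and $\omega_5$. The left side is therefore at least $2(\omega_2+\omega_3-\omega_4,\omega)$. In the basis of simple roots, we have
$$2(\omega_2+\omega_3-\omega_4)-\tilde\alpha=(2,3,4,4,3,2,1,0).\qquad∎$$

Constants of the following kind also occur in Su's work [17].

**Lemma A.3.** *Let $R_{p,m}$ be the set of roots of class $m$ in $Q/Q_p$, and let $\Delta$ be the product of the positive roots of the subsystem. Then*
$$\sum_{\alpha\in R_{p,m}}s_\alpha\Delta=\kappa_{p,m}\Delta.$$
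*If $p\mid m$, then $\kappa_{p,m}=-240,-112,-72,-40$ for $p=1,2,3,5$. If $p\nmid m$, then $\kappa_{p,m}=16,12,10$ for $p=2,3,5$. In each graded piece of $\mathfrak g$ for $Q/Q_p$, the zero weight space of $\rho_p$ has dimension eight.*

*Proof.* The case $p\mid m$ is clear, so let $p\nmid m$. Up to symmetry, $R_{p,m}$ is the set of weights of a half-spin module, of $\Lambda^3\mathbb C^9$, or of $\mathbb C^5\otimes\Lambda^2\mathbb C^5$. The roots orthogonal to $\rho_p$ correspond respectively to:

- the subsets of $\{1,\dots,7\}$ with sum $14$;
- the triples in $\{-4,\dots,4\}$ with sum $0$;
- the pairs in $\{-2,\dots,2\}$ with sum between $-2$ and $2$.

There are eight in each case.

The sum in the statement is $W_p$-anti-invariant, hence a multiple of $\Delta$. We evaluate it at $\rho_p$. The weight $s_\alpha\rho_p$ has the same norm as $\rho_p$. So it is either singular, or it equals $w\rho_p$ with $w\in W_p$ and contributes $\operatorname{sgn}w$. The second case forces $(\alpha,\rho_p)=pe$ with $e\in\mathbb Z$. The roots with $e=0$ contribute $8$. Suppose that $e\ne0$.

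For $p=2$, encode $\alpha$ by $F(u)=\sum_{i=0}^7u^{\pm i}$. The condition becomes
$$(1+u^{-e})F(u)=u^{-7}(1+u)(1+u^2)(1+u^4)(1+u^7).$$
There is one solution for each $e=\pm1,\pm2,\pm4,\pm7$. The permutation underlying $w$ is a product of four transpositions.

For $p=3$, encode $\alpha$ by the sum $F(u)$ of three monomials. The condition becomes $(1+u^{-e}+u^{-2e})F(u)=u^{-4}+\dots+u^4$. There is one solution for each $e=\pm1,\pm3$, and $w$ is a product of three $3$-cycles.

For $p=5$, only the two extreme weights occur, and $w$ is a product of two $5$-cycles.

All these signs are positive. Hence $\kappa_{p,m}$ equals $8+8$, $8+4$ and $8+2$ respectively. ∎

## References

1. N. Andruskiewitsch, I. Angiono, I. Heckenberger, S. Lentner, C. Reiher and L. Vendramin, *Higher Fomin–Kirillov algebras are infinite-dimensional*, arXiv:2610.10144.
2. C. Bärligea, *Skew divided difference operators in the Nichols algebra associated to a finite Coxeter group*, arXiv:1804.06156.
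3. Y. Bazlov, *Nichols–Woronowicz algebra model for Schubert calculus on Coxeter groups*, J. Algebra 297 (2006).
4. A. Beilinson, J. Bernstein and P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).
5. A. V. Borovik, *The structure of finite subgroups of simple algebraic groups*, Algebra i Logika 28 (1989).
6. A. Braverman, M. Finkelberg and D. Gaitsgory, *Uhlenbeck spaces via affine Lie algebras*, Progr. Math. 244 (2006).
7. A. Braverman, M. Finkelberg and D. Kazhdan, *Affine Gindikin–Karpelevich formula via Uhlenbeck spaces*, arXiv:0912.5132.
8. A. Braverman, H. Garland, D. Kazhdan and M. Patnaik, *An affine Gindikin–Karpelevich formula*, Contemp. Math. 610 (2014).
9. K. Chang, *Hurwitz spaces, Nichols algebras, and Igusa zeta functions*, arXiv:2306.10446.
10. A. M. Cohen and R. L. Griess, *Non-local Lie primitive subgroups of Lie groups*, Canad. J. Math. 45 (1993).
11. L. Ein, R. Lazarsfeld and M. Mustață, *Contact loci in arc spaces*, Compos. Math. 140 (2004).
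12. S. Fomin and A. N. Kirillov, *Quadratic algebras, Dunkl elements, and Schubert calculus*, Progr. Math. 172 (1999).
13. T. Gómez and I. Sols, *Moduli space of principal sheaves over projective varieties*, Ann. of Math. 161 (2005).
14. M. Kapranov and V. Schechtman, *Shuffle algebras and perverse sheaves*, Pure Appl. Math. Q. 16 (2020).
15. G. Lusztig, *Homomorphisms of the alternating group $A_5$ into reductive groups*, J. Algebra 260 (2003).
16. A. Milinski and H.-J. Schneider, *Pointed indecomposable Hopf algebras over Coxeter groups*, Contemp. Math. 267 (2000).
17. C. Su, *Equivariant quantum cohomology of cotangent bundle of $G/P$*, Adv. Math. 289 (2016).
18. L. Vendramin, *Nichols algebras associated to the transpositions of the symmetric group are twist-equivalent*, Proc. Amer. Math. Soc. 140 (2012).
19. Y. Zhang, *On the Fomin–Kirillov algebras*, arXiv:2610.20033.
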